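\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Rat}{\operatorname{Rat}}
\newcommand{\FRat}{\operatorname{FRat}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title{Undecidability of the identity, membership, and freeness problems\\ for $2\times2$ rational matrices}
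\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine for which groups $G$ between $\SL(2,\Z)$ and $\GL(2,\Q)$ the basic decision problems about subsemigroups are decidable. The problems are membership in flat rational subsets, in rational subsets, and in finitely generated submonoids, together with the identity problem, the group problem, and the freeness problem. If $G$ is contained in $\Q^*\cdot\GL(2,\Z)$, then all six are decidable. In every other case all six are undecidable. This completes the dichotomy of Diekert, Potapov, and Semukhin, in whose second case decidability was left open.

The negative half follows from two results which hold for every prime $p$. First, no algorithm distinguishes the finite sets which generate $\SL(2,\Z[1/p])$ as a semigroup from those whose semigroup misses the identity matrix. Second, freeness is undecidable for finite sets of nonnegative matrices in $\SL(2,\Z[1/p])$. In particular, the freeness problem is undecidable for $2\times2$ matrices over the natural numbers.
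\end{abstract}

\section{Introduction}\label{sec:intro}

Given a finite set $S$ of square matrices, one would like to know which matrices are products of elements of $S$, and in how many ways. Let $S^+$ be the semigroup generated by $S$. The \emph{semigroup membership problem} asks whether a given matrix lies in $S^+$, and the \emph{identity problem} is the case where this matrix is the identity. The \emph{group problem} asks whether $S^+$ is a group. The \emph{freeness problem} asks whether each element of $S^+$ has only one factorization over $S$. These problems are undecidable once the dimension is large enough. For membership this goes back to Markov~\cite{Markov}. In dimension three it is undecidable whether $S^+$ contains the zero matrix (the \emph{mortality problem})~\cite{Paterson}, and freeness is undecidable for $\N^{3\times3}$~\cite{KBS}. The identity and group problems are undecidable in $\SL(4,\Z)$~\cite{BP}. The usual proofs store a pair of words in one matrix. Cassaigne, Harju, and Karhum\"aki~\cite{CHK} showed that this cannot be done with $2\times2$ matrices, and they left the freeness problem in dimension two open.

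Most of what is known in dimension two is positive. Membership is decidable for rational subsets of $\GL(2,\Z)$, see~\cite{CK}, and for semigroups of nonsingular integer matrices~\cite{PS}. Diekert, Potapov, and Semukhin~\cite{DPS} proved that it is decidable for \emph{flat} rational subsets of $\GL(2,\Q)$ over $\GL(2,\Z)$. They also proved a dichotomy for finitely generated groups $G$ with $\GL(2,\Z)<G\le\GL(2,\Q)$. Either $G\cong\GL(2,\Z)\times\Z^k$, and then rational subset membership is decidable, or $G$ contains a Baumslag--Solitar group $\mathrm{BS}(1,q)$ of infinite index. They left decidability in the second case open. For $\mathrm{BS}(1,q)$ itself the problem is decidable~\cite{CCZ}. Dong's survey~\cite{Dong} lists semigroup membership, the identity problem, and the group problem as open for $\GL(2,\Q)$.

The closest earlier work is a recent paper by Quartz, Shevchenko, De Sterck, and Liu~\cite{QSSL}, who proved that mortality is undecidable for $2\times2$ integer matrices. They construct a fixed set of integer matrices of determinant $\pm p$, for a large prime $p$, such that it is undecidable whether some product maps one given rational line to another. The stabilizer of a rational line in $\GL(2,\Z[1/p])$ is finitely generated. Hence their theorem already implies that rational subset membership is undecidable in that group, and therefore in $\GL(2,\Q)$. It does not settle the problems about finitely generated subsemigroups of $\GL(2,\Q)$. Indeed, membership in the semigroup generated by their nonsingular matrices is decidable by~\cite{PS}.

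The present paper settles these problems, for every prime and for every intermediate group. Our main result is Theorem~\ref{thm:dichotomy}. It states that for $\SL(2,\Z)\le G\le\GL(2,\Q)$ the membership problems for flat rational subsets over $G$, for rational subsets, and for finitely generated submonoids, as well as the identity, group, and freeness problems, are all decidable if $G\le\Q^*\cdot\GL(2,\Z)$ and all undecidable otherwise. Thus the second case of the dichotomy in~\cite{DPS} is always undecidable.

After fixing notation in Section~\ref{sec:pre}, we show in Section~\ref{sec:inv} that a single inversion $z\mapsto1/z$ can check a whole computation. Its derivative multiplies the high digits of $z$ by a number built from the low digits, and this lets a finite automaton compare digits at an unbounded distance. In Section~\ref{sec:auto} we turn this into a finite subset of $\SL(2,\Z[1/p])$ (Theorem~\ref{thm:key}). If the machine does not halt, then all products obey a ping-pong argument. If it halts, then some product is an integer matrix in a prescribed congruence class. Affine maps which read base-$p$ digits, and changes of coordinates which depend on the state of an automaton, are also the basic devices in~\cite{QSSL}. We do not use the counter machine simulation of that paper.

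In Section~\ref{sec:id} we give a fixed finite set which, together with any matrix in that congruence class, generates all of $\SL(2,\Z[1/p])$ as a semigroup. This yields the undecidability of the identity, group, and submonoid membership problems (Theorem~\ref{thm:id}). In Section~\ref{sec:free} we give a fixed set which generates a free semigroup, but acquires a relation as soon as such a matrix is added. This yields the undecidability of the freeness problem for $\N^{2\times2}$ (Theorem~\ref{thm:free}). The dichotomy is proved in Section~\ref{sec:dich}. We do not settle membership in finitely generated sub\emph{groups}. This and other open problems are discussed in Section~\ref{sec:concl}.

\section{Notation and preliminaries}\label{sec:pre}

\subsection{Decision problems}

We write $1$ for the identity matrix, identify scalars with scalar matrices, and let $S^*=S^+\cup\{1\}$. A matrix is \emph{nonnegative} if all its entries are. A finite set $S$ is a \emph{code} if different words over $S$ have different products. The freeness problem asks whether $S$ is a code.

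Let $G\le\GL(2,\Q)$. The family $\Rat(G)$ of \emph{rational subsets} consists of the sets accepted by finite automata whose transitions are labeled by elements of $G$. Following~\cite{DPS}, the family $\FRat(\GL(2,\Q),G)$ of \emph{flat rational subsets over $G$} consists of the finite unions of sets $L_0g_1L_1\cdots g_kL_k$ with $L_i\in\Rat(G)$ and $g_i\in\GL(2,\Q)$. In all decision problems the automata or generators are part of the input. Matrices are given by their entries, with the promise that they lie in $G$ where this is required.

\begin{lemma}\label{lem:red}
The submonoid membership, identity, group, and freeness problems for $G$ reduce to the membership problem for $\Rat(G)$.
\end{lemma}
\begin{proof}
The sets $S^*$ and $S^+$ are rational, and $S^+$ is a group if and only if $s^{-1}\in S^+$ for all $s\in S$. By cancellation, $S$ is a code if and only if $1\notin S^+$ and $1\notin(S^{-1})^*s^{-1}s'S^*$ for all distinct $s,s'\in S$.
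\end{proof}

\subsection{The group $\SL(2,\Z[1/p])$}

Until the end of Section~\ref{sec:free} we fix a prime $p$ and let $\Gamma=\SL(2,\Z[1/p])$. The $p$-adic valuation is denoted by $v$. For rational numbers, $z\equiv z'\bmod p^k$ means $v(z-z')\ge k$. Matrices act by $\mat abcd(z)=(az+b)/(cz+d)$ on $\PP=\Q\cup\{\infty\}$, on the circle $\R\cup\{\infty\}$, and, for positive determinant, on the upper half-plane. We put $v(\infty)=-\infty$ and
\[
D=\{z\in\PP\mid v(z)\ge2\},\qquad E=\{z\in\PP\mid v(z)\le-2\}.
\]
The real arc $[0,\infty]$ is denoted by $I$. A matrix $g\in\SL(2,\R)$ maps $I$ into itself if and only if $g$ or $-g$ is nonnegative. We use the matrices
\[
\sigma=\mat0{-1}10,\qquad\tau=\mat{1/p}00p,\qquad u(x)=\mat1x01,\qquad l(x)=\mat10x1 .
\]
Let $H$ be the group of matrices in $\SL(2,\Z)$ which are diagonal modulo $p^2$. It has finite index, contains $-1$, is closed under transposition, and is normalized by $\sigma$. Finally, let
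\[
C_n=H\tau^nH\quad(n\ge2),\qquad C=\bigcup_{n\ge2}C_n .
\]

\begin{lemma}\label{lem:cone}
Let $n,n'\ge2$.
\begin{enumerate}
\item A matrix $g\in\Gamma$ lies in $C_n$ if and only if $p^ng$ is an integer matrix congruent to $\mat a000$ modulo $p^2$, where $p\nmid a$.
\item The set $C_n$ is the union of the $p^{2n}$ distinct cosets $H\tau^nu(\beta)$, where $\beta$ runs through $p^2\Z$ modulo $p^{2n+2}$.
\item We have $C_nC_{n'}\subseteq C_{n+n'}$, $C_n^{\mathsf T}=C_n$, and $\sigma C_n\sigma^{-1}=C_n^{-1}$.
\item Every $g\in C$ maps $\PP\setminus D$ into $E$.
\end{enumerate}
\end{lemma}
\begin{proof}
The elements of $C_n$ clearly satisfy the congruence in the first item. Conversely, let $p^ng=\mat abcd$ satisfy it. Choose an integer $\beta$ with $a\beta\equiv b\bmod p^{2n+2}$, so that $\beta\in p^2\Z$. Then $p^ngu(-\beta)=\mat a{b'}c{d'}$ with $p^{2n+2}\mid b'$, and $ad'=p^{2n}+b'c$ gives $p^{2n}\mid d'$. Hence $gu(-\beta)\tau^{-n}\in H$. Moreover, $\tau^nu(x)\tau^{-n}=u(x/p^{2n})$ lies in $H$ if and only if $p^{2n+2}\mid x$. This proves the first two items. The third follows from the first and from $\sigma\tau\sigma^{-1}=\tau^{-1}$. The last holds because $H$ preserves $D$ and $E$, and $\tau^n(z)=z/p^{2n}$.
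\end{proof}

\section{Checking a computation by one inversion}\label{sec:inv}

The aim of this section is to prove Lemma~\ref{lem:inv}. Throughout, $\cM$ is a Turing machine with a one-way infinite tape, started on the empty input. We assume that its initial state is not halting and that some instruction leads to a halting state. We begin with a standard encoding of computation histories.

\begin{lemma}\label{lem:hist}
From $\cM$ one can compute a finite alphabet $\Sigma$ with a letter $0$, and a nonempty regular language $R=(0,0)^*R$ over $\Sigma\times\Sigma$, with the following property. The machine $\cM$ halts if and only if there are $1\le k<\ell$ and a word $x=x_0\cdots x_{\ell-1}$ over $\Sigma$ such that
\begin{equation}\label{eq:hist}
(x_{-k},x_0)(x_{1-k},x_1)\cdots(x_{\ell-1-k},x_{\ell-1})\in R,
\end{equation}
where $x_i=0$ for $i<0$.
\end{lemma}
\begin{proof}
Write configurations as words in which one letter carries the state. Let $\Sigma$ consist of their alphabet and two new letters $0$ and $\#$. For words $w,w'$ of equal length let $\langle w,w'\rangle$ be the corresponding word of pairs. Let $R_0$ consist of the words $\langle0^{|c|+1},\#c\rangle$, where $c$ is the initial configuration padded by any number of blanks. Let $R_1$ consist of the words $\langle\#c',\#c\rangle$, where $|c'|=|c|$ and $c$ is the successor of $c'$. Let $R_2\subseteq R_1$ be the subset where $c$ is halting. These languages are regular, and we put $R=(0,0)^*R_0R_1^*R_2(\#,\#)$.

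A halting computation $c_0,\dots,c_h$, padded to a common length $k-1$, gives the solution $x=\#c_0\cdots\#c_h\#$. Conversely, in any solution the second components spell a word $x\in0^*\#c_0\cdots\#c_h\#$, where $c_0$ is initial and $c_h$ is halting. The first components spell a word in $0^*\#c_1'\cdots\#c_h'\#$, where $c_i$ is the successor of $c_i'$. The latter word is a prefix of $0^kx$. Hence $c_i'=c_{i-1}$ for all $i$, and $\cM$ halts.
\end{proof}

We identify $0\in\Sigma$ with the integer $0$, and the other letters with distinct positive integers prime to $p$. Fix a power $\pi=p^e>6\max\Sigma$. We define two regular languages whose letters are integers. In both, the length $m=3\ell$ of a word is a positive multiple of three.
\begin{itemize}
\item $L_A$ consists of the words $a_0\cdots a_{m-1}$ with $a_i=\varepsilon_i+\pi\xi_i$. Here $\varepsilon_i\in\{0,1\}$ and $\xi_i\in\Sigma$, with $\varepsilon_0=1$, $\xi_0=0$, and $\xi_i=0$ unless $3\mid i$.
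\item $L_B$ consists of the words $b_0\cdots b_{m-1}$ with $b_i=\eta_i-\pi d_i$. Here $\eta_0=1$, there is exactly one further index $n$ with $\eta_n\ne0$, and it satisfies $\eta_n=-1$ and $n=3k+1$ for some $k\ge1$. Moreover,
\[
(d_{3i},d_{3i+1},d_{3i+2})=(x_i,-2x_i',x_i'')\qquad(0\le i<\ell)
\]
for letters $x_i,x_i',x_i''\in\Sigma$ with $x_0=0$ and $(x_0',x_0)\cdots(x_{\ell-1}',x_{\ell-1})\in R$.
\end{itemize}
Note that $a_0=b_0=1$, that $0\le a_i<\pi^2$, and that $b_i\ne1$ for $i>0$.

Let $K>2e$ be an integer and $t=p^K$. For a word $w=w_0\cdots w_{m-1}$ of integers we put $[w]=\sum_iw_it^i$.

\begin{lemma}\label{lem:inv}
The following assertions hold.
\begin{enumerate}
\item If $\cM$ halts, then there are $a\in L_A$ and $b\in L_B$ of the same length $m$ with $[a][b]\equiv1\bmod t^m$.
\item Let $a$ and $b$ be nonempty prefixes of words in $L_A$ and $L_B$, of lengths $m$ and $m'$. Let $c,c'\in\Q$ satisfy $v(c)=-j$ and $v(c')=-j'$, where $0<j,j'<K-2e$. Suppose that
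\begin{equation}\label{eq:inv}
([a]+t^mc)\,([b]+t^{m'}c')=1 .
\end{equation}
Then $j=j'$. If in addition $a\in L_A$ and $b\in L_B$, then $\cM$ halts.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $[a]=Y+\pi X$ and $[b]=y-\pi\Delta$, where
\[
Y=\sum\varepsilon_it^i,\qquad X=\sum\xi_it^i,\qquad y=\sum\eta_it^i,\qquad\Delta=\sum d_it^i .
\]
We regard these both as numbers and as polynomials in $t$. We have $y=1$ or $y=1-t^{3k+1}$, and $y$ has the second form if $b\in L_B$. In that case the coefficients of $y^2X$ in the degrees $3i$, $3i+1$, and $3i+2$ are
\begin{equation}\label{eq:tracks}
\xi_{3i},\qquad-2\xi_{3(i-k)},\qquad\xi_{3(i-2k)},
\end{equation}
where $\xi_i=0$ for $i<0$.

For the first assertion take a solution of~\eqref{eq:hist}. Since $R=(0,0)^*R$, we may assume that $x$ begins with at least $\ell/2$ zeros. Put $m=3\ell$ and $\xi_{3i}=x_i$, and let $\varepsilon_i=1$ exactly when $3k+1$ divides $i$. Put $y=1-t^{3k+1}$, $x_i'=x_{i-k}$, and $x_i''=x_{i-2k}$. This defines $a\in L_A$ and $b\in L_B$. Modulo $t^m$ we have $Y\equiv1/y$, $\Delta\equiv y^2X$, and $X^2\equiv0$. Therefore $[a][b]\equiv1-\pi^2y^2X^2\equiv1$.

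For the second assertion let $z$ and $z'$ be the two factors in~\eqref{eq:inv}. Both have valuation $0$, and so does $y$. Put
\[
F_1=y^2Y-y,\qquad F_2=y^2X-\Delta,\qquad\delta=z-1/y=y^{-2}F_1+\pi X+t^mc .
\]
From $zz'=1$ we get $y-z'=yz'\delta$, and hence $z'-y+y^2\delta=y^2z'\delta^2$. This reads
\begin{equation}\label{eq:four}
F_1+\pi F_2+y^2t^mc+t^{m'}c'=y^2z'\delta^2 .
\end{equation}
The coefficients of $F_1$ and $F_2$ have absolute value less than $\pi$. If the lowest nonzero term of such a polynomial has degree $i$, then the valuation of its value lies in $[Ki,Ki+e)$. So, modulo $K$, the valuations of the four terms on the left of~\eqref{eq:four} lie in
\begin{equation}\label{eq:classes}
[0,e),\qquad[e,2e),\qquad(2e,K),\qquad(2e,K),
\end{equation}
respectively, except that the first two terms may vanish. Let $\rho$ be the least of the four valuations. Then $\rho$ is finite and $\rho\not\equiv2e\bmod K$. Also $\rho>0$, because $F_1$ has no constant term.

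Equation~\eqref{eq:four} gives $2v(\delta)\ge\rho$. Assume that equality holds. Then $v(\delta)<\rho$, whereas $y^{-2}F_1$ and $t^mc$ have valuation at least $\rho$. Hence $v(\delta)=v(\pi X)$. The nonzero letters of $\Sigma$ are prime to $p$, so $v(\pi X)\equiv e$ and $\rho\equiv2e\bmod K$. This is a contradiction.

Thus the left side of~\eqref{eq:four} has valuation greater than $\rho$, and at least two of its terms have valuation $\rho$. By~\eqref{eq:classes} these are the last two. This gives $Km-j=Km'-j'$, so $m=m'$ and $j=j'$. It also gives $v(\pi F_2)>Km-j>K(m-1)+2e$, so $F_2$ has no term of degree less than $m$. If $a\in L_A$ and $b\in L_B$, then~\eqref{eq:tracks} now shows that $x_i=\xi_{3i}$ and $x_i'=x_{i-k}$ for all $i<\ell$. Hence~\eqref{eq:hist} holds, and $\cM$ halts.
\end{proof}

\section{From automata to semigroups}\label{sec:auto}

In a semigroup the generators can be multiplied in any order, so the two regular languages have to be enforced by the matrices themselves. This is done in the following theorem, on which both undecidability proofs rest.

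\begin{theorem}\label{thm:key}
From $\cM$ one can compute a finite set $T\subseteq\Gamma$ of nonnegative matrices with the following properties.
\begin{enumerate}
\item If $\cM$ halts, then $T^+\cap\sigma H\ne\emptyset$.
\item Suppose that $\cM$ does not halt. Let $W\subseteq C$, and let $g=g_1\cdots g_k$ with $k\ge1$ and $g_i\in T\cup W$. If $g_1\in W$, then $g(1)\in E$. If $g_1\in T$, then $v(g(1))=\pm1$.
\item In the situation of the second item, suppose that all matrices in $W$ are nonnegative and that $g_1\in T$. Then $g_1$ is determined by the point $g(1)$.
\end{enumerate}
\end{theorem}

We construct $T$ in Section~\ref{sec:constr} and prove the theorem in Section~\ref{sec:keyproof}.

\subsection{Construction of the generators}\label{sec:constr}

Take formal letters $A_a$, $B_b$, and $N$, where $a$ and $b$ range over the letters of $L_A$ and $L_B$. Let $L$ be the regular language of all words
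\[
B_{b_{m'-1}}\cdots B_{b_1}\,N\,A_{a_1}\cdots A_{a_{m-1}}\qquad(a_0\cdots a_{m-1}\in L_A,\ \ b_0\cdots b_{m'-1}\in L_B).
\]
Let $\cA$ be the minimal deterministic automaton for $L$, without a sink state, and let $\iota$ be its initial state. All words in $L$ have the same continuations in $L$, so $\cA$ has a single final state $f$. A state is called \emph{left} if accepting paths visit it before the letter $N$, and \emph{right} if they visit it after $N$. Every state is of exactly one kind.

\paragraph{Coordinates.}
Choose an even number $r\ge2$ and, for the states $s\ne\iota$, distinct integers $z_s\equiv p\bmod p^2$ with $0<z_s<p^r/2$. Choose even numbers $j(s)\ge r+2$ for all states, pairwise distinct except that $j(\iota)=j(f)$. Put
\[
Z_s=\{z\in\Q\mid v(z)=-j(s)\},\qquad U_s=\{z\in\Q\mid z\equiv z_s\bmod p^r\}\ \ (s\ne\iota),\qquad U_\iota=\sigma(U_f).
\]
The sets $U_s$ are pairwise disjoint, and their elements have valuation $\pm1$. For $s\ne\iota$ let
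\[
\psi_s=p^{-r/2}\begin{pmatrix}1&-z_s\\1&p^r-z_s\end{pmatrix},\qquad
\chi_s=\begin{cases}\tau^{j(s)/2}\psi_s&\text{if $s$ is left},\\ \tau^{j(s)/2}\sigma\psi_s&\text{if $s$ is right},\end{cases}
\]
and let $\chi_\iota=\chi_f\sigma^{-1}$. These matrices lie in $\Gamma$. If $z\notin U_s$, then $\psi_s(z)=(z-z_s)/(z-z_s+p^r)$ has valuation $0$. Hence for all states, including $\iota$, we have
\begin{equation}\label{eq:chart}
\chi_s(\PP\setminus U_s)\subseteq Z_s,\qquad\text{equivalently}\qquad\chi_s^{-1}(\PP\setminus Z_s)\subseteq U_s .
\end{equation}

We also need the real arcs $J_s=\chi_s(I)$. We have $\psi_s(I)=[-\alpha_s,1]$ with $\alpha_s=z_s/(p^r-z_s)\in[p^{-r},1]$. Moreover, $J_\iota$ is the closure of the complement of $J_f$, that is, $J_\iota=p^{-j(f)}[-1,1/\alpha_f]$. Consequently:
\begin{itemize}
\item if $s$ is left, then $J_s\subseteq[-\frac14,\frac14]$ and $0$ is an interior point of $J_s$;
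\item if $s$ is right, then $0\notin J_s$ and $\infty$ is an interior point of $J_s$.
\end{itemize}

\paragraph{The base.}
Nothing so far depends on $K$. For even $K$ and $t=p^K$ we interpret the letters as the following matrices in $\Gamma$:
\[
A_a=p^{-K/2}\mat ta01,\qquad B_b=p^{-K/2}\mat1b0t,\qquad N=B_1\sigma A_1 .
\]
Thus $A_a(z)=tz+a$ and $B_b(z)=(z+b)/t$. We choose $K$ such that $K\ge j(s)+2e+r+2$ for all states $s$, and such that every transition $s\xrightarrow{x}s'$ satisfies
\begin{align}
x(J_{s'})&\subseteq J_s,\label{eq:real1}\\
x(J_{s'})&\subseteq t^{-1}\,[\,b-\tfrac14,\,b+\tfrac14\,]\quad\text{if $x=B_b$, or if $x=N$ and $b=1$.}\label{eq:real2}
\end{align}
All large even $K$ have these properties. Indeed, as $K$ grows, $A_a(J_{s'})$ shrinks to $\infty$ for right states $s'$. This gives~\eqref{eq:real1} for $A_a$ and~\eqref{eq:real2} for $N$. For $B_b$ the inclusion~\eqref{eq:real2} always holds, and the intervals in~\eqref{eq:real2} shrink to $0$, which gives~\eqref{eq:real1} for $B_b$ and $N$. The conditions are decidable, so we find $K$ by search.

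With each transition $s\xrightarrow{x}s'$ we associate the matrix $\pm\chi_s^{-1}x\chi_{s'}$. By~\eqref{eq:real1} it maps $I$ into itself, and we choose the sign which makes it nonnegative. Let $T$ be the set of these matrices. The \emph{value} of a path in $\cA$ is the product of its labels. For a path from $s$ to $s'$ with value $h$, the product of the associated matrices is $\pm\chi_s^{-1}h\chi_{s'}$.

\begin{lemma}\label{lem:path}
Suppose that $\cM$ does not halt. If a nonempty path from $s$ to $s'$ has value $h$, then $\chi_s^{-1}h\chi_{s'}$ maps $\PP\setminus U_{s'}$ into $U_s$.
\end{lemma}
\begin{proof}
By~\eqref{eq:chart} it suffices to show that $h(Z_{s'})\cap Z_s=\emptyset$. If the path uses only letters $A_a$, then all points of $h(Z_{s'})$ have nonnegative valuation. If it uses only letters $B_b$, then the same holds for $h^{-1}(Z_s)$, since $B_b^{-1}(z)=tz-b$. In both cases we are done.

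Otherwise the path contains $N$, the state $s$ is left, and $s'$ is right. Its label is a factor of a word in $L$, so
\[
h=B_{b_{m'-1}}\cdots B_{b_0}\,\sigma\,A_{a_0}\cdots A_{a_{m-1}}
\]
for nonempty prefixes $a$ and $b$ of words in $L_A$ and $L_B$. Let $c\in Z_{s'}$ and $c'\in Z_s$. The equation $h(c)=c'$ is equivalent to $([a]+t^mc)([b]-t^{m'}c')=1$. If it holds, then Lemma~\ref{lem:inv} gives $j(s)=j(s')$, and so $s=\iota$ and $s'=f$. But then $a\in L_A$ and $b\in L_B$, and the same lemma shows that $\cM$ halts.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:key}}\label{sec:keyproof}

Suppose that $\cM$ halts, and take $a$ and $b$ from the first part of Lemma~\ref{lem:inv}. They define a path from $\iota$ to $f$ with value
\[
h=t^{-m}\begin{pmatrix}1&[b]\\0&t^m\end{pmatrix}\sigma\begin{pmatrix}t^m&[a]\\0&1\end{pmatrix}
=\begin{pmatrix}[b]&([a][b]-1)/t^m\\t^m&[a]\end{pmatrix}\in\SL(2,\Z).
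\]
Here $[a]\equiv[b]\equiv1\bmod t$. Let $j=j(f)$. In $\tau^{-j/2}h\tau^{j/2}$ the upper right entry of $h$ is multiplied by $p^j$ and the lower left entry is divided by $p^j$. As $j\ge r+2$ and $K-j\ge r+2$, this matrix is congruent to $1$ modulo $p^{r+2}$. Since $p^{r/2}\sigma\psi_f$ and $p^{r/2}(\sigma\psi_f)^{-1}$ are integer matrices, we obtain $\chi_f^{-1}h\chi_f\equiv1\bmod p^2$. Therefore $\pm\chi_\iota^{-1}h\chi_f=\pm\sigma\chi_f^{-1}h\chi_f\in\sigma H$. This proves the first item.

From now on suppose that $\cM$ does not halt. We regard $g_1\cdots g_k$ as a word whose letters are transitions or elements of $W$. We claim that $g(1)\in E$ if $g_1\in W$, and that $g(1)\in U_s$ if $g_1$ is a transition leaving $s$. This implies the second item. We use induction on $k$. If $g_1\in W$, then $g_2\cdots g_k(1)$ is equal to $1$, or lies in $E$, or lies in some $U_s$. So it is not in $D$, and Lemma~\ref{lem:cone} applies. If $g_1$ is a transition leaving $s$, let $g_1\cdots g_i$ be the longest prefix which is a path, and let $s'$ be its last state. Then $g_{i+1}\cdots g_k(1)$ is equal to $1$, or lies in $E$, or lies in $U_{s''}$ with $s''\ne s'$. So it is not in $U_{s'}$, and Lemma~\ref{lem:path} applies. This proves the claim.

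For the third item let $g_1$ be the transition $s\xrightarrow{x}s'$, and put $z=\chi_{s'}g_2\cdots g_k(1)$. Then $\chi_sg(1)=x(z)$. By the claim, $g(1)$ determines $s$. Since $\cA$ is deterministic, it remains to recover $x$ from $s$ and $x(z)$.

Let $s$ be left. All factors are nonnegative, so $z\in J_{s'}$. By~\eqref{eq:real2}, the real number $x(z)$ determines $x$, because the letter $B_1$ does not occur in $L$.

Let $s$ be right, so that $x=A_a$ and $s'$ is right. We show by induction on $k$ that $\chi_sg(1)\equiv a\bmod\pi^2$. If $g_2$ is a transition leaving $s'$, then $v(z)\ge0$ by induction. In all other cases, including $k=1$, the claim and~\eqref{eq:chart} give $z\in Z_{s'}$. Hence $v(tz)\ge K-j(s')>2e$, and $x(z)=tz+a\equiv a\bmod\pi^2$. As $0\le a<\pi^2$, this determines $a$.\qed

\section{The identity problem and the submonoid membership problem}\label{sec:id}

The aim of this section is to prove the following theorem.

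\begin{theorem}\label{thm:id}
Let $p$ be any prime. From a Turing machine $\cM$ one can compute a finite set $S\subseteq\SL(2,\Z[1/p])$ with the following properties. If $\cM$ halts, then $S^+=\SL(2,\Z[1/p])$. Otherwise no element of $S^+$ fixes the point $1\in\PP$.

In particular, the identity problem, the group problem, and the question whether $-1\in S^*$ are undecidable in $\SL(2,\Z[1/p])$.
\end{theorem}

The matrix in $\sigma H$ supplied by Theorem~\ref{thm:key} depends on the halting computation, and we have no bound on its size. We therefore need one finite set which works for the whole coset.

\begin{proposition}\label{prop:W}
There is a finite set $W\subseteq C$ such that $(W\cup\{\gamma\})^+=\Gamma$ for every $\gamma\in\sigma H$.
\end{proposition}

\subsection{Factorizations in $C$}

Let $\cF=\{\zeta\mid|\operatorname{Re}\zeta|\le\frac12,\ |\zeta|\ge1\}$ be the standard fundamental domain for $\SL(2,\Z)$ in the upper half-plane, and let $\zeta_0$ be an interior point of $\cF$. Choose representatives $\kappa$ for the cosets $H\kappa$ in $\SL(2,\Z)$, including $\kappa=1$, and let $\cF'$ be the union of the sets $\kappa\cF$. Then every $H$-orbit meets $\cF'$. Define
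\[
W_0=\{w\in C_2\cup C_3\mid w\cF'\cap\cF'\ne\emptyset\}.
\]
The finiteness statement in the next lemma is an instance of the Siegel property from reduction theory~\cite{Borel}. We include its short proof.

\begin{lemma}\label{lem:siegel}
The set $W_0$ is finite, and $W_0^+$ contains every $g\in C$ with $g(\zeta_0)\in\cF'$.
\end{lemma}
\begin{proof}
For $w\in W_0$ there are representatives $\kappa,\kappa'$ such that $\kappa^{-1}w\kappa'=\mat abcd$ maps some $\zeta\in\cF$ to some $\zeta'\in\cF$. The entries lie in $p^{-3}\Z$. If $c\ne0$, then $\operatorname{Im}\zeta\cdot\operatorname{Im}\zeta'\le c^{-2}\le p^6$. So $\zeta$ and $\zeta'$ lie in a fixed compact set, which bounds the entries. If $c=0$, then $ad=1$ leaves finitely many choices for $a$ and $d$, and $ab=\operatorname{Re}\zeta'-a^2\operatorname{Re}\zeta$ bounds $b$. Hence $W_0$ is finite.

Now let $g\in C$ with $g(\zeta_0)\in\cF'$. By Lemma~\ref{lem:cone} we have $g\in H\tau^nu(\beta)$ with $u(\beta)\in H$. Write $n=n_1+\dots+n_k$ with $n_i\in\{2,3\}$. Put $g_0=1$ and $g_k=g$. For $0<i<k$ choose $g_i\in H\tau^{n_1+\dots+n_i}u(\beta)$ with $g_i(\zeta_0)\in\cF'$. Then $w_i=g_ig_{i-1}^{-1}$ lies in $C_{n_i}$ and maps $g_{i-1}(\zeta_0)\in\cF'$ into $\cF'$. Thus $w_i\in W_0$ and $g=w_k\cdots w_1$.
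\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:W}]
Let $\omega=\mat{p^{-2}}{-1}10$ and
\[
W=W_0\cup\{\omega,\ \omega^{\mathsf T},\ \tau^2,\ \tau^2u(p^2),\ l(p^2)\tau^2\}.
\]
By Lemma~\ref{lem:cone} we have $W\subseteq C$.

First, $W^+$ is dense in $\SL(2,\R)$. Indeed, $\omega$ and $\omega^{\mathsf T}$ are elliptic. They have infinite order, since their trace is not an algebraic integer. Their fixed points in the upper half-plane have real parts $\pm p^{-2}/2$, so they are different. Hence the closure of $W^+$ contains the full rotation groups about two different points, and two such groups generate $\SL(2,\R)$.

Second, for every $x\in\Gamma$ there are $w,w'\in W^+$ with $wx^{-1}w'\in C$. To see this, choose $\alpha,\beta\in\{0,p^2\}$ such that $y=u(\beta)x^{-1}l(\alpha)$ has $y_{11}\ne0$. This is possible because the vectors $(1,0)$ and $(1,p^2)$ span $\Q^2$. For large even $n$, the matrix
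\[
\tau^ny\tau^n=\begin{pmatrix}p^{-2n}y_{11}&y_{12}\\y_{21}&p^{2n}y_{22}\end{pmatrix}
\]
lies in $C$ by the first item of Lemma~\ref{lem:cone}. So we can take $w=\tau^nu(\beta)$ and $w'=l(\alpha)\tau^n$.

Now let $\gamma\in\sigma H$ and $x\in\Gamma$, and choose $w,w'$ as above. For $w''\in W^+$ put
\[
g=\gamma^{-1}\,(wx^{-1}w'w'')^{-1}\,\gamma^{-1}.
\]
Then $g\in\sigma C^{-1}\sigma^{-1}=C$. The formula for $g$, as a function of $w''$, defines a homeomorphism of $\SL(2,\R)$. By density we can therefore choose $w''$ such that $g(\zeta_0)$ lies in the interior of $\cF$. Lemma~\ref{lem:siegel} then gives $g\in W^+$, and $x=w'w''\gamma g\gamma w$ lies in $(W\cup\{\gamma\})^+$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:id}}

Let $S=T\cup W$, with $T$ from Theorem~\ref{thm:key} and $W$ from Proposition~\ref{prop:W}. The set $W$ depends only on $p$, so $S$ is computable from $\cM$. If $\cM$ halts, then $T^+$ contains some $\gamma\in\sigma H$, and hence $S^+=\Gamma$. Otherwise every $g\in S^+$ satisfies $g(1)\in E$ or $v(g(1))=\pm1$, and so $g(1)\ne1$. In this case $S^+$ contains neither $1$ nor $-1$, and it is not a group.\qed

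\begin{remark}
Some $g\in S^*$ satisfies $g(1)=0$ if and only if $\cM$ halts. Hence $S\cup\{\mat1010\}$ is mortal if and only if $\cM$ halts. After clearing denominators, this gives another proof of the undecidability of mortality in dimension two~\cite{QSSL}. Here the nonzero determinants are powers of any prescribed prime. On the other hand, the nonsingular matrices in~\cite{QSSL} are fixed, whereas ours depend on $\cM$.
\end{remark}

\section{The freeness problem}\label{sec:free}

\begin{theorem}\label{thm:free}
Let $p$ be any prime. It is undecidable whether a finite set of nonnegative matrices in $\SL(2,\Z[1/p])$ is a code. It is also undecidable whether a finite subset of $\N^{2\times2}$ is a code, even if all its matrices have the same determinant and this determinant is a power of $p$.
\end{theorem}

The set $W$ of Section~\ref{sec:id} is not suitable here, since we need generators which are free as long as $\cM$ does not halt. We replace it by the set in the next proposition.

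\begin{proposition}\label{prop:V}
There is a finite set $V\subseteq C$ of nonnegative matrices with the following properties.
\begin{enumerate}
\item The sets $w\big((I\cap\PP)\setminus D\big)$, for $w\in V$, are pairwise disjoint.
\item For every $\gamma\in\sigma H$ there are $\ell\ge1$ and two different sequences $(x_1,y_1,\dots,x_\ell,y_\ell)$ over $V$ which give the same product $x_\ell\cdots x_1\,\gamma\,y_1\cdots y_\ell$.
\end{enumerate}
\end{proposition}

The relation will come from counting. We arrange that many of these products are integer matrices, while their norms grow slowly.

\subsection{Cosets with small representatives}

Let $\|\cdot\|$ be the Euclidean operator norm. Recall that $C_n$ consists of $q=p^{2n}$ cosets $Hg$.

\begin{lemma}\label{lem:small}
For every $\varepsilon>0$ there is $\rho$ such that, for all large $n$, at least $(1-\varepsilon)q$ of the cosets $Hg\subseteq C_n$ contain a nonnegative matrix of norm at most $\rho$.
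\end{lemma}
\begin{proof}
Choose $0<\eta<1$ with $3\eta^2p^2\le\varepsilon$. The rows of $\tau^nu(\beta)$ span the lattice
\[
p^{-n}\{(x,y)\in\Z^2\mid y\equiv\beta x\bmod q\},
\]
which has covolume $1$. Call $\beta$ \emph{bad} if this lattice has a nonzero vector of length less than $\eta$. In that case $\beta x\equiv y\bmod q$ for some $0<x<\eta p^n$ and $|y|<\eta p^n$. For fixed $x$, there are at most $2\eta p^n+\gcd(x,q)$ such residues $\beta$ modulo $q$. Since $q$ has $2n+1$ divisors, the sum of $\gcd(x,q)$ over these $x$ is at most $(2n+1)\eta p^n$. So for large $n$ there are at most $3\eta^2q$ bad residues modulo $q$. By Lemma~\ref{lem:cone} they account for at most $3\eta^2p^2q\le\varepsilon q$ cosets.

If $\beta$ is not bad, then a reduced basis of the lattice consists of vectors of length at most $2/(\sqrt3\eta)$. As $H$ has finite index in $\SL(2,\Z)$, the coset $H\tau^nu(\beta)$ then meets a compact set $\Omega\subseteq\SL(2,\R)$ which does not depend on $n$ or $\beta$.

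It remains to achieve nonnegativity. The pairs of fixed points of the hyperbolic elements of $H$ are dense in $(\R\cup\{\infty\})^2$, as for every subgroup of finite index in $\SL(2,\Z)$. Given $g\in\Omega$, take such an element whose attracting fixed point is interior to $I$ and whose repelling fixed point is outside $g(I)$. A high power $h$ of it maps $g(I)$ into the interior of $I$. Thus $hg$ or $-hg$ has positive entries. This condition is open in $g$, so finitely many $h\in H$ suffice for all of $\Omega$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:V}]
Let $\varepsilon=1/(4p^3)$, and let $\rho$ be given by Lemma~\ref{lem:small}. The number $n$ is large and will be fixed at the end. Choose a set $X\subseteq C_n$ of at least $(1-\varepsilon)q$ nonnegative matrices of norm at most $\rho$, lying in different cosets $Hg$.

\emph{Separating the images.} By transposing Lemma~\ref{lem:cone}, every $g\in C_n$ has the form $l(\alpha)\tau^nh$ with $h\in H$ and $\alpha\in p^2\Z$, and the cosets $gH$ correspond to the residues of $\alpha$ modulo $p^{2n+2}$. Call the residue of $\alpha$ modulo $p^{2n-1}$ the \emph{class} of $g$. Each class comprises $p^3$ cosets $gH$. For $z\in\PP\setminus D$ we have $v(h(z))\le1$, and hence
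\[
1/g(z)=\alpha+q/h(z)\equiv\alpha\bmod p^{2n-1}.
\]
So matrices of different classes map $\PP\setminus D$ to disjoint sets.

The transposes of the matrices in $X$ lie in different cosets $gH$. Among them we can choose a set $Y$ with pairwise different classes and $|Y|\ge(1-\varepsilon)q/p^3\ge2\varepsilon q$. If $g,g'\in X$ satisfy $gH=g'H$, then $g^{-1}g'\in H$ has norm at most $\rho^2$. Hence each class contains at most
\[
\mu=p^3\cdot\big|\{h\in H\mid\|h\|\le\rho^2\}\big|
\]
elements of $X$. Partition $X$ into sets $X_1,\dots,X_\mu$, each having pairwise different classes.

For $0\le i\le\mu$ let $h_i=u(ip^2)\,l(p^2)\in H$. These matrices are nonnegative, and the intervals $h_i(I)=[ip^2,ip^2+p^{-2}]$ are pairwise disjoint. Put
\[
X'=h_1X_1\cup\dots\cup h_\mu X_\mu,\qquad Y'=h_0Y,\qquad V=X'\cup Y'.
\]
Two elements of $V$ with different factors $h_i$ map $I$ to disjoint sets. Two elements with the same factor $h_i$ map $\PP\setminus D$ to disjoint sets. This proves the first item. The norms of the elements of $V$ are bounded by a number $\rho_1\ge1$ which does not depend on $n$. We now fix $n$ so large that $\varepsilon q>\rho_1^8$.

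\emph{Counting.} Let $\kappa\in\sigma H=H\sigma$ and $y\in Y'$. We have $x\kappa y\in\sigma H$ if and only if $x\in H\sigma y^{-1}\kappa^{-1}$. This coset is contained in $\sigma C_n^{-1}\sigma^{-1}=C_n$. The elements of $Y'$ lie in different cosets $yH$, and $\sigma$ normalizes $H$. So different $y$ give different cosets $H\sigma y^{-1}\kappa^{-1}$. The set $X'$ meets the same cosets $Hg$ as $X$, and hence misses at most $\varepsilon q$ of them. Since $|Y'|\ge2\varepsilon q$, there are at least $\varepsilon q$ pairs $(x,y)\in X'\times Y'$ with $x\kappa y\in\sigma H$.

Starting with $\kappa=\gamma$ and iterating, we obtain at least $(\varepsilon q)^\ell$ sequences with
\[
x_\ell\cdots x_1\,\gamma\,y_1\cdots y_\ell\in\sigma H\subseteq\SL(2,\Z).
\]
These products have norm at most $\rho_1^{2\ell}\|\gamma\|$, so they take at most $81\|\gamma\|^4\rho_1^{8\ell}$ values. As $\varepsilon q>\rho_1^8$, two of them coincide when $\ell$ is large.
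\end{proof}

\subsection{Proof of Theorem~\ref{thm:free}}

Let $S=T\cup V$, with $T$ from Theorem~\ref{thm:key} and $V$ from Proposition~\ref{prop:V}. The set $V$ depends only on $p$, so $S$ is computable from $\cM$. All matrices in $S$ are nonnegative.

Suppose that $\cM$ halts. Fix a word over $T$ whose product $\gamma$ lies in $\sigma H$, and substitute it in the second item of Proposition~\ref{prop:V}. We obtain two different words over $S$ of the same length and with the same product.

Suppose that $\cM$ does not halt, and let $g$ be the product of a word over $S$. By Theorem~\ref{thm:key}, the point $g(1)$ tells us whether the word is empty, begins with a letter in $T$, or begins with a letter in $V$. In the second case it determines the first letter by the third item of that theorem. In the third case the rest of the word maps $1$ into $(I\cap\PP)\setminus D$, so $g(1)$ determines the first letter by Proposition~\ref{prop:V}. Cancelling the first letter and using induction, we see that different words over $S$ define different maps of $\PP$.

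Thus $S$ is a code if and only if $\cM$ does not halt. Finally, choose $k$ such that $p^kS\subseteq\N^{2\times2}$. This scaling does not change the action on $\PP$, and it preserves relations between words of equal length. Hence $p^kS$ is also a code if and only if $\cM$ does not halt. All its elements have determinant $p^{2k}$.\qed

\section{The algorithmic dichotomy in $\GL(2,\Q)$}\label{sec:dich}

We can now state and prove the main result. It does not require $G$ to be finitely generated. If $G$ is finitely generated and properly contains $\GL(2,\Z)$, then its two cases are those of the dichotomy in~\cite[Sect.~5]{DPS}.

\begin{theorem}\label{thm:dichotomy}
Let $\SL(2,\Z)\le G\le\GL(2,\Q)$. Consider the following problems:
\begin{itemize}
\item membership for $\FRat(\GL(2,\Q),G)$;
\item membership for $\Rat(G)$;
\item membership for finitely generated submonoids of $G$;
\item the identity problem, the group problem, and the freeness problem in $G$.
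\end{itemize}
If $G\le\Q^*\cdot\GL(2,\Z)$, then all of them are decidable. Otherwise all of them are undecidable.
\end{theorem}
\begin{proof}
Every $g\in\GL(2,\Q)$ has a Smith normal form $g=\lambda g'\mat100dg''$ with $\lambda\in\Q^*$, $g',g''\in\SL(2,\Z)$, and $0\ne d\in\Z$; see~\cite[Sect.~4]{DPS}.

Suppose that some $g\in G$ is not in $\Q^*\cdot\GL(2,\Z)$. Then $|d|\ge2$, and $G$ contains $\lambda\mat100d$. Conjugation by this matrix sends $u(x)$ to $u(x/d)$. Let $p$ be a prime divisor of $d$. Then $G$ contains $u(x)$ and $l(x)=\sigma u(-x)\sigma^{-1}$ for all $x\in\Z[1/p]$. These matrices generate $\SL(2,\Z[1/p])$, because $\Z[1/p]$ is a Euclidean ring. All the problems are therefore undecidable by Theorems~\ref{thm:id} and~\ref{thm:free}.

Now let $G\le\Q^*\cdot\GL(2,\Z)$. By Lemma~\ref{lem:red} it suffices to decide the first problem. For this we combine arguments from~\cite{LS} and~\cite[Sect.~6]{DPS}. The labels of the given automata lie in a group $G_1=P\times\GL(2,\Z)$, where $P\cong\Z^k$ is generated by finitely many primes which can be read off from the input.

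Membership for $\Rat(G_1)$ is decidable, uniformly in $P$. Indeed, $\GL(2,\Z)$ is virtually free, so its word problem is context-free~\cite{MS}. Given an automaton and a target $(\lambda,h)\in G_1$, the accepting paths whose value has second component $h$ form an effectively context-free language over the set of transitions. By Parikh's theorem~\cite{Parikh}, the first components of these values form an effectively semilinear subset of $P$. We can test whether it contains $\lambda$.

Next, let $L\in\Rat(G_1)$ and $g\in\GL(2,\Q)$, with $d$ as above. Let $G_2$ be the subgroup of $G_1$ whose second components are congruent to $1$ modulo $d$. It is normal of finite index, and the Smith normal form shows that $g^{-1}G_2g\le G_1$. As $x$ runs through representatives of $G_1/G_2$, we have
\[
Lg=\bigcup_xxg\cdot g^{-1}(x^{-1}L\cap G_2)g .
\]
An automaton for $x^{-1}L\cap G_2$ is obtained by a product construction with the finite group $G_1/G_2$. Its labels can effectively be chosen in $G_2$ by the Fatou property~\cite[Sect.~3]{DPS}. Conjugating the labels by $g$ gives an automaton over $G_1$. Repeating this step, we rewrite any given flat rational set as a finite union of sets $gL$ with $L\in\Rat(G_1)$. A matrix $y$ lies in $gL$ if and only if $g^{-1}y$ lies in $G_1$ and in $L$, which is decidable.
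\end{proof}

\section{Conclusion and open problems}\label{sec:concl}

Theorem~\ref{thm:dichotomy} gives the exact boundary of decidability above $\SL(2,\Z)$, and this boundary is the same for all six problems. Scalar matrices can be added freely. Adding any single matrix which is not a scalar multiple of an element of $\GL(2,\Z)$, together with its inverse, makes every one of the problems undecidable. In particular, the base group $\GL(2,\Z)$ in the membership theorem for flat rational sets in~\cite{DPS} can be enlarged to $\Q^*\cdot\GL(2,\Z)$, and to no group beyond it.

\subsubsection*{Open problems}
\begin{itemize}
\item Is membership in finitely generated subgroups of $\GL(2,\Z[1/p])$ decidable? This question from~\cite{DPS} remains open. Our argument does not survive the addition of inverses. Moreover, under the Greenberg--Shalom hypothesis, a Zariski dense subgroup of $\SL(2,\Z[1/p])$ has finite index unless it is discrete in $\SL(2,\R)$ or in $\SL(2,\Q_p)$; see~\cite[Sect.~3]{BFML}. This suggests that subgroups behave differently from subsemigroups.
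\item In our reductions the generating set depends on the machine. Is there, for every $p$, a single finitely generated submonoid of $\SL(2,\Z[1/p])$ whose membership problem is undecidable?
\item Is the freeness problem decidable for two $2\times2$ matrices, or for upper triangular $2\times2$ matrices? Our proof uses many generators and relies on the inversion $\sigma$.
\end{itemize}

\end{document}
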